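\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Di}{\mathsf{D}}
\newcommand{\Ne}{\mathsf{N}}

\title{Dirichlet-to-Neumann Relation for Arbitrary Poincar\'e-Einstein Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

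\begin{document}

\begin{abstract}
We describe the Dirichlet-to-Neumann relation near any Poincar\'e-Einstein metric with smooth conformal infinity, in every dimension $n+1\geq4$, with no uniqueness, nondegeneracy or topological assumption. The nearby Cauchy data form a smooth manifold. Up to a finite dimensional space, its tangent space is the graph of a pseudodifferential operator whose complete symbol is locally determined. This extends a theorem of Wang. The main step is to show that an $L^2$ infinitesimal Einstein deformation is determined by its Neumann datum. This was known when $\pi_1(\overline M,\partial\overline M)=0$, and had been expected to fail in general.
\end{abstract}
\maketitle

\section{Introduction}

Let $\overline M$ be a compact connected manifold of dimension $n+1\geq4$, with interior $M$ and non-empty, possibly disconnected, boundary $Y$. By a \emph{Poincar\'e-Einstein metric} we mean a $C^2$ conformally compact metric $g$ on $M$ with $Ric(g)=-ng$ whose conformal infinity has a smooth representative $g_0$. By [CDLS, Theorem A], there is a collar of $Y$ in which $g$ takes the \emph{normal form}
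\begin{equation}\label{normal}
g=x^{-2}(dx^2+g(x)),\qquad g(x)=g_0+x^2g_2+\cdots+x^n\log x\,\tilde g_n+x^ng_n+o(x^n).
\end{equation}
Here $g(x)$ is a smooth function of $x$ if $n$ is odd, and of $(x,x^n\log x)$ if $n$ is even. The coefficients preceding $g_n$ are natural differential expressions in $g_0$, and the later ones are differential expressions in $(g_0,g_n)$. No odd power below $n$ occurs, and $\tilde g_n=0$ for $n$ odd. See [FG].

The \emph{Dirichlet-to-Neumann relation} $\sN$ is the set of all \emph{Cauchy data} $(g_0,g_n)$ obtained in this way. Its \emph{linearization} $d\sN_g$ is the set of derivatives $(\dot g_0,\dot g_n)$ along $C^1$ curves of Poincar\'e-Einstein metrics through $g$. The topology on metrics is specified in Section 2.

Let $L=\nabla^*\nabla-2\mathring R$ be the gauged linearized Einstein operator of $g$, and let $\cZ$ be its $L^2$ kernel, which is finite dimensional. The metric is \emph{nondegenerate} if $\cZ=0$. Each $z\in\cZ$ satisfies $x^2z=x^nz_n+o(x^n)$ for a trace-free tensor $z_n$ on $Y$. Set
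$$K=\{z_n:z\in\cZ\}\subset C^\infty(Y;S^2T^*Y).$$
We write $K^\perp$ for the smooth tensors that are $L^2$-orthogonal to $K$, and $\Pi_K$ for the orthogonal projection onto $K$. For a covector $\xi\neq0$, let $\Theta(\xi)$ be the orthogonal projection onto the trace-free tensors annihilated by $\xi$. Finally, put
$$c_n=2^{-n}\frac{\Gamma(-\frac n2)}{\Gamma(\frac n2)}\quad(n\text{ odd}),\qquad
c_n=\frac{(-1)^{\frac n2+1}\,2^{1-n}}{(\frac n2)!\,(\frac n2-1)!}\quad(n\text{ even}).$$

\begin{theorem}\label{thm-main}
Let $g$ be any Poincar\'e-Einstein metric.
\begin{itemize}
\item[(a)] The map $z\mapsto z_n$ is an isomorphism from $\cZ$ to $K$.
\item[(b)] There is a pseudodifferential operator $\Lambda$ on $Y$, unique modulo smoothing operators, such that
$$d\sN_g=\{(\phi,\Lambda\phi+k):\phi\in K^\perp,\ k\in K\}.$$
\item[(c)] If $n$ is odd, $\Lambda$ is classical of order $n$ with principal symbol $c_n|\xi|^n\Theta(\xi)$. If $n$ is even, then
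$$\Lambda=\tfrac12\widetilde\Lambda\log(1+\triangle_{g_0})+\Lambda_0+\Lambda_1.$$
Here $\widetilde\Lambda$ is the linearization of $g_0\mapsto\tilde g_n$, a differential operator with principal symbol $c_n|\xi|^n\Theta(\xi)$. The operator $\Lambda_0$ is classical of order $n$, and $\Lambda_1$ is log-polyhomogeneous of degree $0$.
\item[(d)] The complete symbol of $\Lambda$ at $y\in Y$ is determined by the jets of $g_0$ and $g_n$ at $y$. Its terms of positive degree are determined by the jet of $g_0$ alone.
\end{itemize}
\end{theorem}

Part (b) includes the integrability of infinitesimal deformations. This comes from the next theorem, which says that exchanging finitely many Dirichlet conditions for Neumann conditions always gives a locally well-posed problem.

\begin{theorem}\label{thm-mixed}
Let $g$ be any Poincar\'e-Einstein metric. There is a smooth family of Poincar\'e-Einstein metrics $g_{\phi,\kappa}$, for $(\phi,\kappa)$ near $0$ in $K^\perp\times K$, with $g_{0,0}=g$, whose Cauchy data $(\gamma,\psi)$ satisfy
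$$(1-\Pi_K)(\gamma-g_0)=\phi,\qquad \Pi_K(\psi-g_n)=\kappa.$$
Every Poincar\'e-Einstein metric sufficiently close to $g$ has the same Cauchy data as a member of this family, and is isometric to that member by a map fixing $Y$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] The following are equivalent: $g$ is nondegenerate; $d\sN_g$ contains no pair $(0,k)$ with $k\neq0$; every $\phi$ is the first component of an element of $d\sN_g$. In that case the Dirichlet-to-Neumann map is defined and smooth near $g$, with differential $\Lambda$.
\item[(b)] For a residual set of smooth metrics $g_0$ on $Y$, every Poincar\'e-Einstein metric on $M$ with conformal infinity $[g_0]$ is nondegenerate.
\end{itemize}
\end{corollary}

Graham [Gr1] computed the linearized Dirichlet-to-Neumann map of the hyperbolic ball for $n$ odd, and Guillarmou, Moroianu and Schlenker [GMS] treated certain warped products. Our starting point is the theorem of Wang [Wa]. It gives the pseudodifferential property and the principal symbol for $n$ odd, assuming that all nearby boundary metrics have unique fillings. Its proof uses the invertibility of $L$. Theorem \ref{thm-main} removes the restriction on $n$ and both of these conditions. For $\cZ=0$, Theorem \ref{thm-mixed} is the perturbation theorem of [GL], [Bi1] and [Le].

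The main difficulty is Theorem \ref{thm-main}(a). Unique continuation near $Y$ is due to Biquard [Bi2] and Anderson and Herzlich [AH]. Anderson [An, Proposition 3.1 and Remark 3.2] obtained the global statement when $\pi_1(\overline M,Y)=0$, and also when $Y$ is connected and the universal cover has no Killing fields. He used it to prove that the moduli space is a manifold when $\pi_1(\overline M,Y)=0$. He left open whether that hypothesis can be dropped, and he expected the global unique continuation statement to be false in general, for example for disconnected $Y$. Theorems \ref{thm-main}(a) and \ref{thm-mixed} settle both questions for smooth conformal infinities. Anderson also allows finite boundary regularity, which we do not treat.

If $z_n=0$, then $z$ is a Lie derivative of $g$ near $Y$. The vector field can be continued analytically, but it may return to the boundary changed by a Killing field. We show that a non-zero Killing field of the kind that arises here would force the boundary of the universal cover to be connected, so that no such change occurs. The proof adapts Frankel's argument [Fr], and the focusing argument behind topological censorship [GSWW], [GSW], to torus actions on Riemannian Einstein manifolds.

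Section 2 sets up the linearization, and Section 3 collects the elliptic theory and fixes the gauge. Section 4 proves Theorem \ref{thm-main}(a). Section 5 constructs the Poisson operator and $\Lambda$. Theorem \ref{thm-mixed} is proved in Section 6, and the remaining statements in Section 7.

\section{Geometric Setting and Linearization}

Fix $g$ in the form (\ref{normal}), and let $\chi(x)$ be a cutoff supported in the collar and equal to $1$ near $Y$. We express tensors in the frame $dx/x$, $dy^i/x$. Thus $O(x^s)$ refers to the $g$-norm, and the boundary value $h|_Y$ of a $2$-tensor is that of $x^2h$.

Let $\sV_b$ be the smooth vector fields on $\overline M$ tangent to $Y$. Let $\sA^\delta$ be the space of tensors that are $O(x^\delta)$ together with all their iterated $\sV_b$-derivatives. Let $\sE_l$ be the Fr\'echet space of smooth tensors on $M$ which near $Y$ have the form
$$u=\sum_{j=0}^nx^ju_j+x^n\sum_{i=1}^l(\log x)^iu_{n,i}+u',\qquad u'\in\sA^{n+1/2},$$
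with coefficients smooth on $Y$. Put $\sE=\bigcup_l\sE_l$. Closeness and differentiability in $\sE$ always refer to some fixed $\sE_l$.

A metric $g'\in\sE$ is \emph{adapted} if $g'|_Y=dx^2+\gamma$ for a metric $\gamma$ on $Y$. A symmetric tensor $h\in\sE$ is adapted if $h|_Y$ is tangential. Every Poincar\'e-Einstein metric is isometric to an adapted one, and the curves and families in Section 1 are understood to consist of adapted metrics.

The normal form of an adapted metric $g'$ is found by solving $|d\log\hat x|_{g'}=1$ with $\hat x/x\to1$, and then following the gradient lines of $\hat x$ [Gr2, Lemma 2.1]. Both steps are noncharacteristic first order problems, whose expansions are computed by successive integration in $x$. Hence the Cauchy data depend smoothly on $g'\in\sE$.

Write $E(g)=Ric(g)+ng$, with linearization $E'$ at $g$. Let $\beta h=\delta h+\frac12d\tr h$, and let $J=\nabla^*\nabla+n$ act on $1$-forms. The standard identities are
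\begin{equation}\label{ident}
2E'=L-2\delta^*\beta,\qquad 2\beta\delta^*=J,\qquad \beta L=J\beta,\qquad \tr L=(\nabla^*\nabla+2n)\tr.
\end{equation}

\begin{lemma}\label{lem-geod}
Let $h=x^{-2}(a\,dx^2+2\,dx\cdot b+c)\in\sE$ be adapted, with $b$ and $c$ tangential. Near $Y$ there is a unique vector field $X=v\,x\partial_x+V$, with $V$ tangential and $v,V$ vanishing on $Y$, such that $h^\natural=x^2(h+\cL_Xg)$ is tangential. Put $\Di h=h^\natural|_{x=0}$, and let $\Ne h$ be the coefficient of $x^n$ in $h^\natural$. Then:
\begin{itemize}
\item[(a)] $(\Di,\Ne)$ is the differential at $g$ of the Cauchy data map, and $\Di h=h|_Y$.
\item[(b)] $\Ne h$ is a sum of differential operators, determined by $g_0$, applied to the coefficients of $h$. Those acting on the coefficient of $x^j(\log x)^i$ have order at most $n-j$.
\item[(c)] If $E'h=0$, the only logarithmic term of $h^\natural$ through order $n$ is $x^n\log x\,\widetilde\Lambda\Di h$, where $\widetilde\Lambda=0$ for $n$ odd.
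\end{itemize}
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{lie}
x^2\cL_Xg=2x\,dx\cdot dv+2\,dx\cdot g(x)(\partial_xV,\cdot)+v(x\partial_x-2)g(x)+\cL_Vg(x).
\end{equation}
So the unique solution is
\begin{equation}\label{vV}
v=-\frac12\int_0^xa\,\frac{dt}t,\qquad V=-\int_0^xg(t)^{-1}(b+t\,d_Yv)\,dt,
\end{equation}
and $h^\natural=c+v(x\partial_x-2)g(x)+\cL_Vg(x)$. Since $v=O(x)$ and the components of $V$ are $O(x^2)$, this gives (b). Differentiating the normal form along a curve gives (a).

For (c), recall the tangential Einstein equation for $g(x)$ from [FG]. Its indicial roots are $0,n$ on trace-free tensors and $0,2n$ on the trace part. Hence $\Di h$ determines all terms of $h^\natural$ that are larger than $x^n$. They must agree with the derivative of the formal solution along $g_0+s\Di h$.
\end{proof}

\section{Elliptic Theory and Gauge Fixing}

Let $\sV^1$ be the bundle of trace-free tangential tensors on $Y$. The indicial operators of $L$ and $J$ are diagonal, with entries $s(n-s)+c$ ([GL], [Wa]). The constant $c$ is $0$ for $L$ on $\sV^1$, and is $n+1$ or $2n$ on every other summand. Thus $L$ has the roots $0$ and $n$ on $\sV^1$, and all other roots of $L$ and $J$ lie outside $(-1,n+1)$.

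Let $C^{k,\alpha}_\delta=x^\delta C^{k,\alpha}(M,g)$. We use the following case of [Le, Theorem C and Propositions D, E]. For $k=0,1$, the operators $L$ and $J$ are Fredholm of index zero from $C^{k+2,\alpha}_\delta$ to $C^{k,\alpha}_\delta$, for $0<\delta<n$ and $-1<\delta<n+1$ respectively, and their kernels are their $L^2$ kernels. In particular $J$ is invertible, and the range of $L$ is the annihilator of $\cZ$.

Let $\pi$ be the orthogonal projection onto $\cZ$. Define $\mathcal G:C^{0,\alpha}_1\to C^{2,\alpha}_1$ by $L\mathcal G=1-\pi$ and $\pi\mathcal G=0$. Let $B^k_m$ be the Banach space of tensors whose $\sV_b$-derivatives of order at most $m$ lie in $C^{k,\alpha}_1$. Then $\bigcap_mB^k_m=\sA^1$.

\begin{lemma}\label{lem-reg}
Let $A$ be $L$ or $J$, and let $u\in C^{2,\alpha}_1$. If $Au\in B^0_m$ then $u\in B^2_m$. If $Au\in\sE_l$ then $u\in\sE_{l+1}$. In both cases $u$ depends continuously, in the stated space, on $Au$ and on $u\in C^{2,\alpha}_1$.
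\end{lemma}
\begin{proof}
The Fredholm property gives a compact set $M_0\subset M$ such that
\begin{equation}\label{apriori}
\|u\|_{C^{2,\alpha}_1}\leq C\Big(\|Au\|_{C^{0,\alpha}_1}+\sup_{M_0}|u|\Big).
\end{equation}
Let $\Phi_t$ be the flow of $V\in\sV_b$. Since $g\in\sA^0$, the operator $A$ and its pullback by $\Phi_t$ differ by $O(t)$ as maps $C^{2,\alpha}_1\to C^{0,\alpha}_1$. If $Au\in B^0_1$, applying (\ref{apriori}) to $(\Phi_t^*u-u)/t$ gives $\cL_Vu\in C^{2,\alpha}_1$. The commutator $[\cL_V,A]$ maps $B^2_m$ to $B^0_m$, so the first statement follows by induction.

For the second, write $A=I(x\partial_x)+A'$ with $I$ the indicial operator. Then $A'$ is a polynomial in $\sV_b$ whose coefficients lie in $\sE$ and vanish on $Y$. Suppose $u$ has an expansion modulo $\sA^{j-1/2}$, where $1\leq j\leq n$. Then $I(x\partial_x)u$ has one modulo $\sA^{j+1/2}$. Integrating this ordinary differential equation shows that $u$ does too. A new logarithm can appear only at the root $n$.
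\end{proof}

For $z\in\cZ$, the same recursion gives $z=x^nz_n+O(x^{n+1/2})$ with $z_n$ a section of $\sV^1$. Hence $\Di z=0$ and $\Ne z=z_n$. By (\ref{ident}) and the maximum principle, $\tr z=0$ and $\delta z=0$. Integration by parts on $\{x\geq\epsilon\}$ gives
\begin{equation}\label{green}
\int_M\langle Lh,z\rangle=-n\int_Y\langle h|_Y,z_n\rangle\qquad\text{if $h\in\sE$ and $h|_Y$ takes values in $\sV^1$}.
\end{equation}

\begin{lemma}\label{lem-gauge}
Let $h\in\sE$, with $h|_Y$ taking values in $\sV^1$. If $Lh=0$ then $E'h=0$. If $E'h=0$, there is $h'\in\sE$ with $Lh'=0$, $h'|_Y=h|_Y$ and $\Ne h'=\Ne h$.
\end{lemma}
\begin{proof}
If $Lh=0$ then $J\beta h=0$. So $\beta h=0$ and $E'h=0$.

Conversely, $\beta h$ vanishes on $Y$ because $h|_Y$ is tangential and trace-free. So $\omega=-2J^{-1}\beta h$ lies in $\sE\cap\sA^1$. The tensor $h'=h+\delta^*\omega$ satisfies $\beta h'=0$ and $E'h'=0$, and hence $Lh'=0$. By the uniqueness in Lemma \ref{lem-geod}, $(\delta^*\omega)^\natural=0$.
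\end{proof}

We also need Koiso's inequality [Ko]. If $g$ is hyperbolic, then $L=\nabla^*\nabla-2$ on trace-free tensors, and for these $\|\nabla h\|^2\geq(n+1)\|h\|^2$. Together with (\ref{ident}), this gives
\begin{equation}\label{koiso}
L\geq n-1\quad\text{on }L^2\qquad\text{if $g$ is hyperbolic.}
\end{equation}

\section{Unique Continuation}

If $g$ is hyperbolic, then $\cZ=0$ by (\ref{koiso}). So in this section we assume that the Weyl tensor $W$ of $g$ is not identically zero.

Let $\widetilde M$ be the universal cover and $\Gamma$ its deck group. Let $G$ be the isometry group of $\widetilde M$, and let $G^0$ be its identity component. Their Lie algebra $\mathfrak g$ is the space of Killing fields of $\widetilde M$. Put
$$\Gamma_0=\Gamma\cap G^0,\qquad \mathfrak z=\{X\in\mathfrak g:\sigma_*X=X\text{ for all }\sigma\in\Gamma_0\}.$$
Let $C=\{0<x<\epsilon\}$ be any collar, and let $\widetilde C$ be its preimage in $\widetilde M$.

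\subsection{An Invariant Convex Domain}

\begin{lemma}\label{lem-convex}
The quotient $\Gamma_0\backslash G^0$ is compact. There is a closed $G$-invariant domain $U\subset\widetilde C$, with smooth boundary $\Sigma$, which meets every component of $\widetilde C$ and has the following properties. The closure $\Omega$ of $\widetilde M\setminus U$ is compact modulo $\Gamma$, and the principal curvatures of $\Sigma=\partial\Omega$ for the outward normal are at least some $\lambda>0$.
\end{lemma}
\begin{proof}
Since $|W|\to0$ at $Y$, the set where $|W|$ is maximal is non-empty, $G$-invariant, and compact modulo $\Gamma$. As $G$ acts properly, $G=\Gamma D$ for a compact set $D\subset G$. So $\Gamma\backslash G$ is compact, and hence carries a right invariant probability measure. Its component $\Gamma_0\backslash G^0$ is compact as well.

Let $\rho$ be a smooth positive function on $M$ equal to $1/x$ near $Y$. By (\ref{normal}), $\nabla^2\rho=\rho\,(g+O(x^2))$. Define
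$$\bar\rho(p)=\int_{\Gamma\backslash G}\rho(\sigma p)\,d\sigma.$$
This function is smooth and $G$-invariant.

Let $B\subset\widetilde M$ be compact, with $\Gamma B=\{\rho\leq R\}$. The set $GB=\Gamma DB$ is compact modulo $\Gamma$, and the orbit of any point outside it lies in $\{\rho>R\}$. At such a point $\bar\rho>R$, and $\nabla^2\bar\rho>0$ if $R$ is large. Hence $\bar\rho$ is proper on $M$ and strictly convex outside a compact set. Take $U=\{\bar\rho\geq c\}$ for a large regular value $c$.
\end{proof}

The connected group $G^0$ preserves each component of $U$. It follows that \emph{$\Gamma_0$ preserves each component of $\widetilde C$}.

\subsection{Killing Fields}

\begin{lemma}\label{lem-bochner}
Let $X_1,\dots,X_r$ be commuting Killing fields, and let $F=\det g(X_a,X_b)$. Then $\dv\nabla\log F\geq2rn$ wherever $F>0$.
\end{lemma}
\begin{proof}
A change of basis multiplies $F$ by a constant, so we may take the $X_a$ orthonormal at the given point. With $F_{ab}=g(X_a,X_b)$, we have there
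$$\dv\nabla\log F=\sum_a\dv\nabla F_{aa}-\sum_{a,b}|\nabla F_{ab}|^2.$$
Bochner's formula gives $\dv\nabla F_{aa}=2|\nabla X_a|^2+2n$. Since the fields commute, $\nabla F_{ab}=-2\nabla_{X_b}X_a$, and this vector is orthogonal to every $X_c$. As $\nabla X_a$ is skew, it follows that $|\nabla X_a|^2\geq2\sum_b|\nabla_{X_b}X_a|^2$. Summing over $a$ proves the lemma.
\end{proof}

\begin{proposition}\label{prop-conn}
If $\mathfrak z\neq0$, then $U$ is connected, and hence so is $\widetilde C$.
\end{proposition}

In particular, a non-hyperbolic Poincar\'e-Einstein manifold with a non-zero Killing field has $\pi_1(\overline M,Y)=0$.

\begin{proof}
Suppose that $U$ is disconnected.

\emph{Step 1: orbit volumes.} The normalizer of $\Gamma_0$ in $G^0$, divided by $\Gamma_0$, is a closed subset of $\Gamma_0\backslash G^0$. Its identity component $S$ is therefore a compact connected Lie group, and its Lie algebra is $\mathfrak z$. The group $S$ acts on $\Gamma_0\backslash\widetilde M$, and $\Gamma$ acts on $S$ by conjugation. Let $r\geq1$ be the rank of $S$.

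For a maximal torus $T\subset S$, choose a basis $X_1,\dots,X_r$ of its integer lattice and put
$$F_T=\det g(X_a,X_b)\in C^\infty(\widetilde M).$$
This does not depend on the basis. So $F_{\sigma T\sigma^{-1}}(\sigma p)=F_T(p)$ for $\sigma\in\Gamma$. The maximal tori form a compact homogeneous space, on which $F_T$ depends continuously. Hence $F_T$ is bounded on $\Omega$, uniformly in $T$.

If $F_T(p)=0$, the stabilizer in $T$ of the image of $p$ contains a circle. So $\{F_T=0\}$ is a countable union of zero sets of non-zero Killing fields. Each of these has codimension at least two.

\emph{Step 2: a shortest path.} For $0<\varepsilon\leq1$ let
$$\ell(\varepsilon)=\inf_{T,\zeta}\int_\zeta(F_T+\varepsilon)^{-1/2r}\,ds.$$
Here $T$ ranges over the maximal tori, and $\zeta$ over the paths joining distinct components of $U$. By transversality some such path avoids $\{F_T=0\}$. Thus $\ell(\varepsilon)$ is bounded as $\varepsilon\to0$.

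Every competing path has a competing subpath in $\Omega$. On $\Omega$ the integrand is at least a constant $c_0>0$, independent of $T$ and $\varepsilon$. Using $\Gamma$, we may move the initial point into a fixed compact set. By the Arzel\`a-Ascoli theorem, the infimum is attained at some $(T,\zeta)$ with $\zeta\subset\Omega$. For this $T$ put
$$f=\frac1{2r}\log(F_T+\varepsilon),\qquad b=\frac{\varepsilon}{F_T+\varepsilon}\in(0,1].$$
Then $\zeta$ is a geodesic of the smooth metric $e^{-2f}g$, and it meets $\Sigma$ orthogonally at both ends.

By minimality, no point of $\zeta$ is focal for the initial piece of $\Sigma$. This includes the endpoint. Indeed, a $\Sigma$-Jacobi field vanishing there would be null for the non-negative index form with both ends free on $\Sigma$. It would then satisfy the natural boundary condition at the endpoint, and so vanish identically.

The normal exponential map therefore defines a smooth function $u$ near $\zeta$, with $|\nabla u|_g=e^{-f}$, which vanishes on the initial piece of $\Sigma$. Let $\nu=e^f\nabla u$. Let $A$ and $H=\dv\nu$ be the second fundamental form and mean curvature of the level sets of $u$, with respect to $g$ and $\nu$.

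At the initial point $A\leq-\lambda$. At the endpoint $u|_\Sigma$ has a local minimum, and so $A\geq\lambda$ there.

\emph{Step 3: focusing.} The function $s\mapsto\log(e^s+\varepsilon)$ is convex, with derivative $1-b$ at $s=\log F_T$. So Lemma \ref{lem-bochner} gives
\begin{equation}\label{lapf}
\dv\nabla f\geq n(1-b).
\end{equation}
This holds on the dense set $\{F_T>0\}$, and hence everywhere.

The fields $X_a$ preserve $e^{-2f}g$ and are tangent to $\Sigma$. They are therefore tangent to the level sets of $u$, and $\nu\,g(X_a,X_b)=2A(X_a,X_b)$. Write a prime for differentiation along $\nu$. Where $F_T>0$, $f'$ equals $(1-b)/r$ times the trace of $A$ on the $r$-dimensional span of the $X_a$. Where $F_T=0$, we have $df=0$. In both cases
\begin{equation}\label{fA}
|f'|\leq\|A\|\leq|A|,
\end{equation}
where $\|A\|$ is the operator norm and $|A|$ the Hilbert-Schmidt norm.

Since $\nabla_\nu\nu=-\nabla f+f'\nu$, the identity $H'=\dv(\nabla_\nu\nu)-|A|^2-Ric(\nu,\nu)$ becomes
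$$H'=-\dv\nabla f+f''+f'H-|A|^2+n.$$
Put $\theta=H-f'$. By (\ref{lapf}) and (\ref{fA}),
$$(e^{-f}\theta)'=e^{-f}\big(n-\dv\nabla f+f'^2-|A|^2\big)\leq n\,b\,e^{-f}.$$
At both ends $A$ is definite, so $|H|-\|A\|\geq(n-1)\lambda$. By (\ref{fA}), $\theta\leq-(n-1)\lambda$ at the initial point and $\theta\geq(n-1)\lambda$ at the endpoint. Integrating along $\zeta$ gives
\begin{equation}\label{gap}
\int_\zeta b\,e^{-f}\,ds\geq\frac{2(n-1)\lambda c_0}{n}.
\end{equation}

\emph{Step 4: doubling $\varepsilon$.} Put $\mu=1-2^{-1/2r}>0$. By convexity on $0\leq b\leq1$,
$$(F_T+2\varepsilon)^{-1/2r}=e^{-f}(1+b)^{-1/2r}\leq e^{-f}(1-\mu b).$$
Now use $(T,\zeta)$ as a competitor for $\ell(2\varepsilon)$. By (\ref{gap}),
$$\ell(\varepsilon)-\ell(2\varepsilon)\geq\frac{2\mu(n-1)\lambda c_0}{n}\qquad\text{for all }0<\varepsilon\leq\tfrac12.$$
Hence $\ell(2^{-j})\to\infty$, which contradicts Step 2.
\end{proof}

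\subsection{Proof of Theorem \ref{thm-main}(a)}

We use the following result of Biquard [Bi2, Th\'eor\`eme 2]. Let $h$ solve $E'h=0$ near $Y$, with $h(\partial_x,\cdot)=0$ and $|h|_g=o(x^n)$. Then $h=0$ near $Y$.

Suppose $z\in\cZ$ and $z_n=0$, so that $z\in\sA^{n+1/2}$. By (\ref{vV}), the vector field of Lemma \ref{lem-geod} lies in $\sA^{n+1/2}$, and so does $x^{-2}z^\natural$. Biquard's theorem gives $z^\natural=0$. Thus $z=\cL_{X_0}g$ on some collar $C$, with $X_0\in\sA^{n+1/2}$.

We first continue $X_0$ to $\widetilde M$, as in [An]. The metric is real analytic in harmonic coordinates, and so is $z$, because $Lz=0$. Consider the equation $\cL_Xg=\tau z$ for a vector field $X$ and a constant $\tau$. Differentiating once expresses $\nabla dX^\flat$ linearly in terms of $X$ and $\tau$. So the solutions correspond to the parallel sections $(X^\flat,dX^\flat,\tau)$ of an analytic connection on $T^*\oplus\wedge^2T^*\oplus\mathbb R$.

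For an analytic connection the local and restricted holonomy groups coincide [KN, Chapter II, Theorem 10.8]. Hence a parallel section on a connected open subset of $\widetilde M$ extends to all of $\widetilde M$. Taking $\tau=1$, we obtain a vector field $X$ on $\widetilde M$ with $\cL_Xg=z$. Taking $\tau=0$, we see that on each component $C_i$ of $\widetilde C$,
$$X-X_0=Z_i\qquad\text{for some }Z_i\in\mathfrak g.$$

Let $\sigma\in\Gamma$ and $\sigma C_i=C_j$. Since the lift of $X_0$ is $\Gamma$-invariant,
\begin{equation}\label{cocycle}
\sigma_*X-X=\sigma_*Z_i-Z_j
\end{equation}
on $C_j$. Both sides are Killing fields of $\widetilde M$, so this holds everywhere.

If $\sigma\in\Gamma_0$, then $j=i$ for every $i$. So (\ref{cocycle}) shows that all differences $Z_i-Z_{i'}$ lie in $\mathfrak z$. If $\mathfrak z=0$, these differences vanish. If $\mathfrak z\neq0$, then $\widetilde C$ has only one component, by Proposition \ref{prop-conn}. In either case all the $Z_i$ are equal.

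Subtracting their common value from $X$, we may assume that they vanish. By (\ref{cocycle}), $X$ then descends to $M$, and it equals $X_0$ near $Y$. Finally $JX^\flat=\beta z=0$, so $X=0$ and $z=0$.\qed

\section{Linearized Einstein Equation}

We construct the Poisson operator from its symbol, which allows for the logarithms in (\ref{normal}) and for the kernel of $L$. Related constructions are in [JS], [GZ], [Wa] and [Us].

\subsection{Normal Operator}
Work in a chart of $Y$, with a $g_0$-orthonormal frame. Freeze the coefficients of $L$, written as a polynomial in $x\partial_x$ and $xD_y$, at $(0,y)$. Replacing $D_y$ by $\xi\neq0$ gives an ordinary differential operator $N$ in the variable $t=x|\xi|$. It is the Fourier transform of $L$ on hyperbolic space.

Let $\sS$ be the space of vector valued functions of $t>0$ which have an expansion as in $\sE$ at $t=0$, and which decrease rapidly with all derivatives at infinity. Let $\sS_0$ consist of those that vanish at $t=0$.

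\begin{lemma}\label{lem-model}
The map $N:\sS_0\to\sS_0$ is bijective, and its inverse is smooth in $(y,\xi/|\xi|)$.
\end{lemma}
\begin{proof}
Let $d$ be the rank of the bundle. The point $t=0$ is regular singular, with $d$ exponents $\leq0$ and $d$ exponents $\geq n$. So the solutions of $Nw=0$ that vanish at $t=0$ form a $d$-dimensional space, and they are $O(t^n)$.

At infinity, $t^{-2}N$ differs from $-\partial_t^2+1$ by a first order operator with $O(1/t)$ coefficients. So there is an exponential dichotomy, with a $d$-dimensional space of decaying solutions.

Applying (\ref{koiso}) to wave packets gives $N\geq n-1$ on $L^2(t^{-n-1}dt)$. Hence these two spaces intersect trivially, and they are complementary. This proves injectivity.

Given $w_0\in\sS_0$, variation of constants gives one solution of $Nw=w_0$ with the required behaviour at $0$, and another with the required behaviour at infinity. Their difference is a sum of elements of the two spaces. Subtracting these gives a solution in $\sS_0$. Finally, the operators $N$ for different $(y,\xi/|\xi|)$ are conjugate under rotations, which gives the smoothness.
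\end{proof}

\subsection{Poisson Operator}
Say that a function of $(x,y,\xi)$ has \emph{degree $-j$} if it is a finite sum of terms $|\xi|^{-j}(\log|\xi|)^lw(x|\xi|)$, where $w\in\sS$ depends smoothly on $(y,\xi/|\xi|)$. Expanding the coefficients of $L$ at $x=0$ gives
$$e^{-iy\xi}Le^{iy\xi}\sim N+L_1+L_2+\cdots.$$
Here $L_j$ is a sum of terms $x^j(\log x)^l$, with $l\leq j/n$, times polynomials in $x\partial_x$, $x\xi$ and $D_y$. It lowers the degree by $j$ and produces profiles in $\sS_0$. It contains no logarithm if $j<n$ or if $n$ is odd.

The cutoff $\chi(t)$ times a constant element of $\sV^1$ is mapped by $N$ into $\sS_0$. So by Lemma \ref{lem-model} there are unique matrices $p_j$ of degree $-j$, acting on $S^2T^*Y$, with
\begin{equation}\label{rec}
Np_0=0,\quad p_0|_{x=0}=\tf,\qquad Np_j=-\sum_{i=1}^jL_ip_{j-i},\quad p_j|_{x=0}=0.
\end{equation}
Here $\tf$ is the projection onto $\sV^1$. Through order $t^n$, the right sides involve only the terms of the earlier $p_i$ of order less than $n$. So at most two powers of $\log t$ occur in the expansion of any $p_j$ through that order.

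Cut off near $\xi=0$, and form an asymptotic sum $p\sim\sum p_j$ in the class of symbols in $\xi$ with values in $\sS$. Then $\Op(p)$ maps smooth compactly supported tensors into $\sE$. The coefficients of $\Op(p)\phi$ are obtained by quantizing the coefficients of $p$ at $x=0$.

Call an operator \emph{residual} if its kernel is a smooth function of the source point in $Y$ with values in $\sE$. By (\ref{rec}), $L\Op(p)$ is residual and vanishes on $Y$. Integration by parts in $\xi$ shows that $\Op(p)$ is residual away from the boundary diagonal.

Take a partition of unity $\chi_a$ on $Y$, and cutoffs $\tilde\chi_a$ equal to $1$ near the support of $\chi_a$. Put
$$P_0=\sum_a\chi\,\tilde\chi_a\Op(p^a)\chi_a,$$
where $p^a$ is the symbol built in the $a$-th chart. Then $P_0\phi|_Y-\tf\phi$ is a smoothing operator with values in $\sV^1$. After subtracting its extension by $\chi$, we may assume that $P_0\phi|_Y=\tf\phi$. The operator $LP_0$ is residual and vanishes on $Y$, since the commutators of $L$ with the cutoffs vanish there.

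By Lemma \ref{lem-reg}, $\mathcal GLP_0$ is also residual and vanishes on $Y$. Define the \emph{Poisson operator}
$$P=P_0-\mathcal GLP_0.$$
Then $LP=\pi LP_0$, and (\ref{green}) gives
\begin{equation}\label{poisson}
P\phi|_Y=\tf\phi,\qquad LP\phi=0\quad\text{for }\phi\in K^\perp.
\end{equation}

\subsection{Scattering Matrix}
To account for the trace, put
$$P_1\phi=\cL_Xg,\qquad X=-\tfrac1{2n}\chi\,(\tr_{g_0}\phi)\,x\partial_x.$$
Then $E'P_1\phi=0$, and $P_1\phi|_Y=\phi-\tf\phi$ by (\ref{lie}). Define
$$\Lambda=\Ne(P+P_1).$$
By Lemma \ref{lem-geod}(b), this is a log-polyhomogeneous pseudodifferential operator of degree $n$.

\begin{proposition}\label{prop-relation}
The set $\mathscr R=\{(\Di h,\Ne h):h\in\sE\text{ adapted},\ E'h=0\}$ is equal to
$$\{(\phi,\Lambda\phi+k):\phi\in K^\perp,\ k\in K\}.$$
\end{proposition}
\begin{proof}
For $\phi\in K^\perp$ and $z\in\cZ$, the tensor $P\phi+P_1\phi+z$ solves $E'h=0$, by (\ref{poisson}) and Lemma \ref{lem-gauge}. Its data are $(\phi,\Lambda\phi+z_n)$.

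Conversely, let $E'h=0$ and $\phi=\Di h$. Apply Lemma \ref{lem-gauge} to $h-P_1\phi$, obtaining $h'$. By (\ref{green}), $\phi\in K^\perp$. Then $h'-P\phi$ lies in the kernel of $L$ and vanishes on $Y$. So it belongs to $\cZ$, and $\Ne h-\Lambda\phi\in K$.
\end{proof}

Since $K$ is a finite dimensional space of smooth tensors, $\mathscr R$ determines $\Lambda$ modulo smoothing operators. To compute the symbol near a given point, we may therefore assume that one $\chi_a$ equals $1$ there.

\begin{proposition}\label{prop-symbol}
The operator $\Lambda$ has the properties (c) and (d) of Theorem \ref{thm-main}.
\end{proposition}
\begin{proof}
By (\ref{lie}) and (\ref{vV}), $\Ne P_1$ is a differential operator of order at most $n$, and $g_n$ enters it only through the term $\frac{2-n}{2n}(\tr\phi)g_n$. If $n$ is odd, parity shows that this is the only term. The coefficient of $x^n\log x$ in $(P_1\phi)^\natural$ is $\frac{2-n}{2n}(\tr\phi)\tilde g_n$. So $\widetilde\Lambda$ has order zero on pure trace tensors.

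The term of degree $n-j$ in the symbol of $\Ne P$ is computed from $p_0,\dots,p_j$ and their derivatives. By (\ref{rec}), these are locally determined by $N,L_1,\dots,L_j$. Those operators depend only on the jets of $g_0$ and $g_n$, and only on the jet of $g_0$ if $j<n$. This proves (d).

Now suppose that $j<n$ or that $n$ is odd. Then the equation for $p_j$ has no logarithm on its right side through order $t^n$. So the only logarithmic term of $p_j$ through that order is
$$q_j(y,\xi)\,x^n\log(x|\xi|),$$
where $q_j$ is homogeneous of degree $n-j$ and takes values in $\sV^1$. This term contributes $q_j\log|\xi|$ to the symbol of $\Lambda$. It also contributes $q_j$ to the symbol of the operator giving the coefficient of $x^n\log x$ in $(P\phi)^\natural$.

By Lemma \ref{lem-geod}(c), the latter operator equals $\widetilde\Lambda\tf$ on $K^\perp$, and hence equals it modulo smoothing operators. For $n$ odd, all the $q_j$ therefore vanish, and $\Lambda$ is classical. For $n$ even, the logarithmic terms of positive degree in the symbol of $\Lambda$ are $\log|\xi|$ times the corresponding terms of $\widetilde\Lambda$. The symbol of $\frac12\log(1+\triangle_{g_0})$ is $\log|\xi|$ plus a classical symbol of order zero, so the decomposition in (c) follows.

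It remains to find the principal symbol of $\Lambda$ for $n$ odd, and of $\widetilde\Lambda$ for $n$ even. On the range of $\Theta(\xi)$, the operator $N$ is the scalar $-(t\partial_t)^2+nt\partial_t+t^2$. There $p_0$ is therefore multiplication by
$$\frac{2^{1-n/2}}{\Gamma(n/2)}\,t^{n/2}\,\mathrm K_{n/2}(t),$$
where $\mathrm K_{n/2}$ is Macdonald's function. Its coefficient of $t^n$ for $n$ odd, and of $t^n\log t$ for $n$ even, is $c_n$. As $p_0$ is tangential on this subspace, the principal symbol there is $c_n|\xi|^n$.

The kernel of $\Theta(\xi)$ is spanned by $g_0$ and the symmetric products of $\xi$ with covectors. The principal symbol kills $g_0$ by the first paragraph. For a vector field $\eta$ on $Y$, apply Proposition \ref{prop-relation} and Lemma \ref{lem-geod}(c) to $h=\cL_{\chi\eta}g$. This gives
$$\Lambda\cL_\eta g_0-\cL_\eta g_n\in K,\qquad \widetilde\Lambda\cL_\eta g_0=\cL_\eta\tilde g_n.$$
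So $\eta\mapsto\Lambda\cL_\eta g_0$ and $\eta\mapsto\widetilde\Lambda\cL_\eta g_0$ have order at most one. Hence the principal symbol also kills the products with $\xi$.
\end{proof}

\section{Mixed Boundary Problem}

We now prove Theorem \ref{thm-mixed}. We use the gauge of [Bi1]. As in [An], the cokernel of $L$ is absorbed by varying the boundary metric.

For a tensor $\phi$ on $Y$, let $\hat\phi=\chi x^{-2}\phi$. For $\gamma$ near $g_0$, put $e_\gamma=g+\chi x^{-2}(\gamma-g_0)$ and
$$Q(\gamma,u)=E(g')+\delta^*_{g'}\beta_{e_\gamma}u,\qquad g'=e_\gamma+u.$$
Since $E(e_\gamma)$ vanishes on $Y$, the map $Q$ is smooth from a neighborhood of $(g_0,0)$ in $C^{m+3}(Y)\times B^2_m$ to $B^0_m$.

Suppose $Q(\gamma,u)=0$, with $(\gamma,u)$ near $(g_0,0)$. The Bianchi identity gives $(\nabla^*\nabla-Ric(g'))\beta_{e_\gamma}u=0$. As $Ric(g')<0$ and $\beta_{e_\gamma}u\to0$ at $Y$, the maximum principle gives $\beta_{e_\gamma}u=0$. So $g'$ is Einstein.

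\emph{Existence.} Given small $(\phi,z)\in K^\perp\times\cZ$, consider the equations
\begin{equation}\label{system}
Q(g_0+\phi+k,u)=0,\qquad \pi u=z
\end{equation}
for $(k,u)\in K\times B^2_0$. Their derivative in $(k,u)$ at the origin is
$$(k,u)\mapsto(E'\hat k+\tfrac12Lu,\ \pi u).$$
For $z'\in\cZ$ we have $\delta z'=0$. So (\ref{ident}) and (\ref{green}) give
$$\int_M\langle E'\hat k,z'\rangle=-\frac n2\int_Y\langle k,z'_n\rangle.$$
By Theorem \ref{thm-main}(a), the map $k\mapsto\pi E'\hat k$ is thus an isomorphism from $K$ to $\cZ$. Hence the derivative is invertible. The implicit function theorem gives a unique small solution $(k,u)$, for $(\phi,z)$ small in $C^3(Y)\times\cZ$.

\emph{Regularity.} Near the origin, the derivative of $Q$ in $u$ is close to $\frac12L$ as a map $B^2_0\to B^0_0$. So it satisfies (\ref{apriori}), and so do its averages along segments. If $\phi$ is smooth, the difference quotient argument of Lemma \ref{lem-reg} therefore gives $u\in B^2_m$ for all $m$.

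The same argument shows that the derivative of (\ref{system}) at this solution, being invertible for $m=0$, is invertible for every $m$. We can then apply the implicit function theorem in $B^2_m$ at each such solution. It shows that $(\phi,z)\mapsto u\in\sA^1$ is smooth on one fixed neighborhood of the origin.

Near $Y$, the equation $Q=0$ has the form
$$I_\gamma(x\partial_x)u=-2E(e_\gamma)+Q'(u).$$
Here $I_\gamma$ is the indicial operator of $L$ with $\gamma$ in place of $g_0$. Each term of $Q'$ either has a coefficient vanishing on $Y$ or is at least quadratic in $u$ and its $\sV_b$-derivatives. So the recursion of Lemma \ref{lem-reg} applies, and shows that $u$ is a smooth function of $(\phi,z)$ with values in $\sE$. We have obtained a smooth family of adapted Poincar\'e-Einstein metrics.

\emph{Parametrization.} Let $\psi(\phi,z)$ be the Neumann datum of this family. The derivative of $(k,u)$ at the origin in the direction $(0,z)$ is $(0,z)$. Hence the derivative of $\kappa=\Pi_K(\psi-g_n)$ in this direction is $z_n$. By Theorem \ref{thm-main}(a) and the finite dimensional implicit function theorem with parameters, we may use $(\phi,\kappa)$ in place of $(\phi,z)$. This defines $g_{\phi,\kappa}$.

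\emph{Uniqueness.} Let $g'$ be an adapted Poincar\'e-Einstein metric close to $g$, with boundary metric $\gamma$. Then $g'-e_\gamma$ is small in $\sA^1$. For small $X\in C^{3,\alpha}_1$, let $\Phi_X(p)=\exp_pX$, using the exponential map of $g$. The map
$$X\mapsto\beta_{e_\gamma}(\Phi_X^*g')\in C^{1,\alpha}_1$$
is $C^1$. At $g'=g$ and $X=0$, its derivative is the isomorphism $X\mapsto JX^\flat$. So it vanishes at some small $X$; compare [Bi1, Section I.4].

Now $u=\Phi_X^*g'-e_\gamma$ is a small solution of $Q(\gamma,u)=0$. Hence $\Phi_X^*g'$ belongs to our family. The map $\Phi_X$ moves points a $g$-distance $O(x)$. So it extends by the identity on $Y$ and satisfies $x\circ\Phi_X/x\to1$. It therefore identifies the two normal forms, and the Cauchy data agree.\qed

\section{Proof of Theorem \ref{thm-main}}

Part (a) was proved in Section 4, and parts (c) and (d) are Proposition \ref{prop-symbol}. For (b), Lemma \ref{lem-geod}(a) gives $d\sN_g\subset\mathscr R$. By Proposition \ref{prop-relation}, the map
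$$\mathscr R\to K^\perp\times K,\qquad(\phi,\psi)\mapsto(\phi,\Pi_K\psi)$$
is bijective. By Theorem \ref{thm-mixed}, applied to the curves $s\mapsto g_{s\phi,s\kappa}$, its restriction to $d\sN_g$ is already surjective. Hence $d\sN_g=\mathscr R$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm-main}(a) and (b), each of the three conditions in (a) is equivalent to $K=0$. The last assertion of (a) then follows from Theorem \ref{thm-mixed}.

For (b), note that metrics in normal form have remainders in $\sA^{n+3/4}$. They therefore lie in a separable subspace of $\sE_1$. So countably many of the families of Theorem \ref{thm-mixed} contain all of them, up to isometry. We may restrict each family to $\phi$ in an open set and $\kappa$ in a closed ball.

In such a family the Dirichlet datum is $g_0+\phi+k(\phi,\kappa)$, with $k\in K$. Consider its values at the points where $\partial_\kappa k$ is singular. They form a locally closed set, because $\kappa$ ranges over a compact set. This set has no interior, by Sard's theorem applied for each fixed $\phi$. So it is nowhere dense. At every other point of the family, all variations of the Dirichlet datum are realized, and the metric is nondegenerate by (a).
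\end{proof}

We finish by comparing with the earlier results. The projection $\Theta(\xi)$ is the principal symbol of the operator $\tf-\tf\delta^*(\delta\tf\delta^*)^{-1}\delta\tf$ in [Wa]. So for $n$ odd and $K=0$ we recover Wang's formula. The value $c_3=\frac13$ agrees with [Gr1].

The space $K$ cannot be omitted from Theorem \ref{thm-main}. Consider the AdS-Schwarzschild metrics [HP],
$$w^{-1}dr^2+w\,d\tau^2+r^2g_{S^{n-1}},\qquad w=r^2+1-mr^{2-n},\qquad m=r_+^{n-2}(1+r_+^2),$$
where $\tau$ has period $4\pi r_+/(nr_+^2+n-2)$. At $r_+^2=(n-2)/n$ the period is stationary in $r_+$, while $m$ is not. The boundary metric depends only on the period, and at fixed period $g_n$ is a non-constant affine function of $m$. So $d\sN_g$ contains a pair $(0,k)$ with $k\neq0$, and this happens in every dimension $n+1\geq4$.

\end{document}
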